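\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\ZZ}{\mathbb{Z}}

\title{Realizability and Eulerian polynomials of simplicial oriented matroids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Simplicial oriented matroids are the combinatorial counterparts of simplicial hyperplane arrangements. In rank three many of them cannot be realized by hyperplanes. It is shown that this phenomenon disappears in high rank: every connected simplicial oriented matroid of rank at least six is realizable and comes from a finite Weyl groupoid. This yields a complete list. As an application, the Eulerian polynomial of every simplicial oriented matroid, of any rank, is shown to have only real zeros.
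\end{abstract}

\section{Introduction}

A real hyperplane arrangement is simplicial if its chambers are simplicial cones. These arrangements go back to Melchior \cite{Me}, and they share many properties with finite Coxeter groups. For example, their chambers form a lattice \cite{BEZ} and their complexified complements are aspherical \cite{De}. Neither fact depends on the hyperplanes being flat: both hold for simplicial oriented matroids \cite{BEZ}, \cite{Co}. Dyer and Wang \cite{DW} described the latter as groupoids with abstract root systems. This raises the question which simplicial oriented matroids exist, and whether they are realizable.

In rank three one deals with arrangements of pseudolines. Cuntz \cite{C2} enumerated the simplicial ones with up to 27 elements. Those with at most 14 elements are realizable, but many larger ones are not; see also the infinite families in \cite{Be}. Even the catalogue \cite{Gr} of straight examples is still growing \cite{Si}. Rank four was studied in \cite{GS}, \cite{Ge} and \cite{JP}. In higher rank, the crystallographic arrangements were classified by Cuntz and Heckenberger \cite{CH}, and the supersolvable simplicial arrangements by Cuntz and M\"ucksch \cite{CM}. Both classifications assume a linear realization and a strong additional property. Whether connected non-realizable examples exist in high rank seems to have been open.

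A second question concerns the Eulerian polynomial, which counts chambers by their descents. For finite Coxeter groups it has only real zeros. This was conjectured by Brenti \cite{Br}, and the last case was settled by Savage and Visontai \cite{SV}. For restrictions of reflection arrangements the weaker property of $\gamma$-positivity was obtained in \cite{DH}. Gal \cite{Ga} proved that the $h$-polynomial of a flag sphere of dimension at most four has only real zeros, and that this fails from dimension five on. Thus his theorem covers simplicial oriented matroids up to rank five and no further.

Here both questions are approached by the method which Heckenberger \cite{H} used to classify arithmetic root systems. One attaches a labeled diagram to each basis, moves it by reflections, and excludes subdiagrams with the help of subsystems of smaller rank. In \cite{H} the restrictions on the labels come from a bicharacter. No such datum exists for an oriented matroid, and its role is taken by the Sylvester--Gallai theorem, applied in suitable contractions. The main results are Theorems~\ref{t-class} and~\ref{t-real}. The first states that connected simplicial oriented matroids of rank at least six are realized by crystallographic arrangements, and lists them. The second states that the Eulerian polynomial has only real zeros in every rank.

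The classification in ranks three, four and five remains open. For rank five, Theorem~\ref{t-lines} gives a partial result. Two published computer-assisted results are used: realizability up to 14 pseudolines \cite{C2}, and, for the explicit list, the classification in \cite{CH}. Terminology and basic facts on oriented matroids are taken from \cite{OM}.

\section{On diagrams and reflections}
\label{s-diag}

Let $M$ be a simple oriented matroid of rank $n$ on a set $E$, considered up to relabeling and reorientation. It is \textit{connected} if it is not a direct sum. Flats of rank two are called \textit{lines}. An element $e$ is a \textit{wall} of a tope $T$ if changing the sign of $T$ at $e$ gives a tope. Throughout, $M$ is \textit{simplicial}, that is, the faces of each tope form a Boolean lattice. Then each tope has $n$ walls, and the zero sets of its faces are the flats spanned by subsets of the walls. The following facts are standard, see \cite[Chs.~4 and 6]{OM}.

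\begin{itemize}
\item[(O1)] For a flat $F$, the restriction $M|F$ and the simplified contraction $M/F$ are simplicial. The elements of $M/F$ are called \textit{classes}. They are the sets $L\setminus F$, where $L$ is a flat covering $F$. Let $D$ and $X$ be topes of $M|F$ and $M/F$. The walls of the tope $X\circ D$ are the walls of $D$ together with one element from each wall of $X$. Such topes are called \textit{adapted} to $F$. A tope is adapted to $F$ if and only if some of its walls span $F$.
\item[(O2)] If $T$ is adapted to $F$ and $L$ is any flat, then $L\cap F$ is spanned by walls of the tope $T|L$. To see this, restrict to $L$ the face of $T$ with zero set $F$.
\item[(O3)] If a simple oriented matroid of rank three has $t_m$ lines with $m$ elements, then $\sum_m(3-m)t_m\ge3$. Equality holds exactly in the simplicial case. In particular there is a line with two elements (Sylvester--Gallai).
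\item[(O4)] The topes containing a given face whose zero set is a line with $m$ elements form a cycle of length $2m$. These cycles generate the fundamental group of the tope graph.
\end{itemize}

In rank two, a tope orders the elements linearly from one of its walls to the other. Flats will often be identified with the corresponding restrictions.

Since the cycles in (O4) are even, the walls $e_i(T)$ of all topes can be indexed by $I=\{1,\dots,n\}$ in a coherent way. This means that the tope $iT$ across the wall $e_i(T)$ satisfies
\[
e_i(iT)=e_i(T),\qquad e_j(iT)\in\cl\{e_i(T),e_j(T)\}.
\]
More precisely, $e_j(iT)$ is the element next to $e_i(T)$ on this line. For $J\subset I$ set $F_J(T)=\cl\{e_j(T)\mid j\in J\}$. The \textit{$J$-residue} of $T$ consists of the topes reached from $T$ by crossing walls with indices in $J$. It is a copy of the set of topes of $F_J(T)$.

Set $m_{ij}(T)=|F_{ij}(T)|$. The \textit{diagram} $\Gamma(T)$ has vertex set $I$, and $i,j$ are joined by an edge with label $m_{ij}(T)$ if $m_{ij}(T)\ge3$. For real arrangements these diagrams and results like the next lemma appear in \cite{CM}.

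\begin{lemma}\label{l-refl}
Let $T$ be a tope.

(i) A vertex $j$ is isolated in $\Gamma(T)$ if and only if $e_j(T)$ is a coloop.

(ii) One has $m_{jk}(kT)=m_{jk}(T)$. If $j\ne k$ is not adjacent to $k$, then $e_j(kT)=e_j(T)$, $jkT=kjT$, and $j$ has the same neighbors in $\Gamma(kT)$ as in $\Gamma(T)$.

(iii) $M$ is connected if and only if $\Gamma(T)$ is connected.

(iv) Suppose that $i,j\notin J$ are joined by a path with all inner vertices in $J$. Then they are adjacent in the diagram of the induced tope of $M/F_J(T)$. In particular, contractions of a connected $M$ are connected.
\end{lemma}

\begin{proof}
(i) If $j$ is isolated, then $T$ and $jT$ have the same walls. Their faces with zero set $F=F_{I\setminus\{j\}}(T)$ are opposite cocircuits. Every $e\ne e_j(T)$ has the same sign in $T$ and $jT$, and hence lies in $F$. The converse is clear.

(ii) Only the last assertion needs proof. By (i), $j$ is not adjacent to $i$ if and only if $e_j(T)$ is a coloop of $F_{ijk}(T)$. This condition is the same for $T$ and $kT$.

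(iii) Suppose that no edge joins the parts of a partition $I=I_1\cup I_2$. By (ii) this holds for all topes, with the same flats $F_{I_1}$ and $F_{I_2}$. Every element is a wall of some tope, so $M$ is their direct sum. The converse is clear.

(iv) By induction one may assume that $J=\{k\}$. Edges between vertices other than $k$ survive the contraction. Let $i,j$ be non-adjacent neighbors of $k$. By (ii), $e_k(jiT)$ is an element of $F_{ijk}(T)$ outside $F_{ik}(T)\cup F_{jk}(T)$. It gives a third class.
\end{proof}

Suppose now that $M$ is connected of rank three, and let $Z=F_{12}(T)$ have $m$ elements. The $\{1,2\}$-residue of $T$ is called a \textit{star} of $Z$, and the walls $e_3(T')$ of its $2m$ topes are the \textit{sides} of the star. The passage from $T'$ to $iT'$, where $i\in\{1,2\}$, is a \textit{bend} if $i$ is adjacent to $3$.

\begin{lemma}\label{l-star}
The number of sides equals the number of bends and is at least $m$. No line contains three sides.
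\end{lemma}

\begin{proof}
Since diagrams are connected, one of any two consecutive passages is a bend. The star forms a single cell of the pseudoline arrangement $M\setminus Z$. The walls of this cell are the sides, and its corners correspond to the bends. Finally, the restriction of the cell to a line has only two walls.
\end{proof}

\section{Flats of rank two and three}

\begin{thm}\label{t-lines}
In a connected simplicial oriented matroid of rank at least five, every line has at most four elements.
\end{thm}

The Coxeter arrangement $H_4$ shows that this fails in rank four.

\begin{proof}
Let $Z$ be a line with $m\ge5$ elements. After restricting to a connected subdiagram of a tope adapted to $Z$, one may assume that $n=5$. Call a class of $M/Z$ \textit{free} if it has one element, and \textit{attached} otherwise. Let $T$ be adapted to $Z$. By Lemma~\ref{l-refl}(i), the class of a wall $e_i(T)\notin Z$ is attached if and only if $i$ is adjacent to one of the two vertices belonging to $Z$.

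\textit{Step 1. The attached classes span $M/Z$.}
Suppose that they lie in a proper flat $G\supset Z$. Choose $T$ adapted to $Z$ and $i$ with $e_i(T)\notin G$ such that the distance from $i$ to the vertices of $Z$ is minimal. This distance is at least two. Let $j$ follow $i$ on a shortest path. Then $e_j(T)\in G$ by minimality, and hence $e_j(iT)\notin G$. By Lemma~\ref{l-refl}(ii), $iT$ is adapted to $Z$ and the rest of the path survives. So $(iT,j)$ contradicts the minimality.

\textit{Step 2. An ordinary line.}
Apply (O3) to the attached classes. One obtains a flat $U\supset Z$ of rank four such that $U/Z$ has exactly two attached classes. Let $L,L'$ be the corresponding flats of rank three. They are connected, and so is $U$. Therefore the number $k$ of classes of $U/Z$ is at least three.

Crossing a free wall does not change the adjacencies of the vertices of $Z$. Thus the two neighbors of a free class in the cyclic order of $U/Z$ are both free or both attached. Consequently two free classes are never consecutive. So either $k=3$, or $k=4$ and free and attached classes alternate.

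\textit{Step 3. A bound on the sides.}
Let $z\in Z$, and let $r$ be the number of lines of $L$ through $z$ other than $Z$. In the connected rank three oriented matroid $U/z$, the line $L/z$ has $r+1$ elements. Every other element lies on $L'/z$ or comes from one of the $k-2$ free classes. Lemma~\ref{l-star} gives $r+1\le 2+(k-2)$, that is, $r\le k-1$.

Now consider a star of $Z$ in $L$. It has at least $m\ge5$ sides, and each of the $r$ lines contains at most two of them. Hence $r=3$, $k=4$, and there are at most six sides.

\textit{Step 4. Central symmetry.}
Let $X_0,X_1,\dots,X_4=-X_0$ be consecutive topes of $U/Z$, where the attached wall of $X_0$ is $L\setminus Z$. For a tope $D$ of $Z$ with wall $z$, let $\varepsilon_t(D,z)$ record whether in $\Gamma(X_t\circ D)$ the vertex of $z$ is adjacent to the vertex with attached class.

Crossing a free class gives $\varepsilon_{t+1}=\varepsilon_t$ by Lemma~\ref{l-refl}(ii). Crossing an attached class reverses all signs on this class. Since opposite topes have the same labeled graph of walls, this gives $\varepsilon_{t+1}(D,z)=\varepsilon_t(-D,z)$. Two attached classes are crossed, so $\varepsilon_4=\varepsilon_0$. On the other hand, $X_4=-X_0$ implies $\varepsilon_4(D,z)=\varepsilon_0(-D,z)$.

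Thus, in the star of $Z$ in $L$, the two passages through any $z\in Z$ are both bends or both not. There are at most $6<2m$ bends, so for some $z$ neither is a bend. Then two of the three lines through $z$ from Step~3 have just one element besides $z$. The star has at most $1+1+2$ sides, a contradiction.
\end{proof}

For $0\le s\le n$ let $\cD_n^s$ be the oriented matroid of the roots $x_p\pm x_q$, where $1\le p<q\le n$, and $2x_p$, where $p\le s$. Thus $\cD_n^0=D_n$, $\cD_n^n=B_n$ and $\cD_3^0=A_3$.

\begin{prop}\label{p-rank3}
If $M$ is connected and $n\ge6$, then every connected flat $Y$ of rank three is isomorphic to some $\cD_3^s$.
\end{prop}

\begin{proof}
For $y\in Y$ apply Theorem~\ref{t-lines} to the line $Y/y$ of $M/y$. It follows that $y$ lies on at most four lines of $Y$. Each of them has at most four elements, so $|Y|\le13$. Simplicial arrangements of at most 14 pseudolines are stretchable \cite{C2}. Hence $Y$ can be regarded as a set of points in the real projective plane.

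Choose a line $\{z,w\}$ with two elements, and let $z,w$ be the horizontal and the vertical point at infinity. All four passages in a star of this line are bends. So the convex hull of the other points is a rectangle with horizontal and vertical sides. These points occupy at most three rows and three columns.

If two adjacent sides both had an inner point, then the opposite corner would lie on five lines. One may therefore assume that the vertical sides have no inner points. Then $Y$ consists of $z$, $w$, the four corners, $a\le2$ inner points of horizontal sides, and possibly one interior point $p$. These at most three additional points lie in one column. By (O3) one has $t_2=3+t_4$.

Suppose that $p$ is absent. For $a=0$ one obtains $\cD_3^0$. For $a=1,2$ the pair $(t_2,t_4)$ is $(6,1)$ or $(7,2)$, which is impossible.

Suppose that $p$ is present and lies on $\delta$ diagonals. For $a=0,1,2$ the pair $(t_2,t_4)$ is $(9-3\delta,0)$, $(10-3\delta,1)$ and $(12-3\delta,3)$, respectively. Hence $\delta=2$ and $p$ is the center. This configuration is $\cD_3^{a+1}$, with $z=2x_3$, $w=x_1-x_2$ and $p=x_1+x_2$.
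\end{proof}

\begin{lemma}\label{l-classical}
Let $T$ be a tope of $\cD_3^s$. Every element lies on at most four lines, and the following assertions hold.

(i) Suppose that $\Gamma(T)$ has an edge with label $4$. Then $s\in\{2,3\}$, and $\Gamma(T)$ is a path $k,i,j$ with $m_{ki}=3$ and $m_{ij}=4$. The wall $e_j$ lies on four lines. If $s=3$, then so does $e_i$, and all topes have the same diagram. If $s=2$, then $m_{ij}(kT)=3$.

(ii) Suppose that $\Gamma(T)$ is a triangle. Then all labels are $3$. If $\alpha,\beta,\gamma$ are the simple roots in any order, then $\alpha+\beta$ and $\alpha+\beta+\gamma$ are roots, and the latter is next to the former on the line through $\alpha+\beta$ and $\gamma$.

(iii) The star formed by the $(I\setminus\{i\})$-residue of $T$ has three or four bends. If it has three, then either $s=0$ and $i$ is an end of the path $\Gamma(T)$, or $i$ lies on an edge with label $4$.

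(iv) Crossing the wall $i$ replaces the simple root $\alpha_j$ by $\alpha_j+c_{ij}\alpha_i$. Here $c_{ij}=0$ if $m_{ij}=2$ and $c_{ij}=1$ if $m_{ij}=3$. In the situation of (i) one has $(c_{ij},c_{ji})=(2,1)$. If $s=3$, then using the roots $x_p$ instead of $2x_p$ gives $(1,2)$.
\end{lemma}

\begin{proof}
After a signed permutation of the coordinates there are two cases. If $2x_3$ is a root, the simple roots are $x_1-x_2$, $x_2-x_3$, $2x_3$. The diagram is a path, whose second label is $4$ if and only if $2x_2$ is a root. Otherwise the simple roots are $x_1-x_2$, $x_2-x_3$, $x_2+x_3$. The first is adjacent to the other two, and these are adjacent if and only if $2x_2$ is a root. Everything except (iii) is read off directly.

In (iii) the sides are the vertices of the convex hull of the roots with $\alpha_i$-coefficient one, after rescaling. For $\alpha_i=x_1-x_2$, and for $\alpha_i=x_2-x_3$ in the first case, the hull is a parallelogram. In the remaining cases it is, up to signs, the hull of the roots $x_p+x_q$ and the existing roots $2x_p$. This is a triangle for $s=0,3$ and a quadrilateral for $s=1,2$.
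\end{proof}

\section{Cycles in diagrams}

In this section and the next one, $M$ is connected and $n\ge6$. Proposition~\ref{p-rank3} will be used without further reference. The following two statements correspond to the exclusion of double triangles and cycles in \cite{H}.

\begin{lemma}\label{l-diamond}
No diagram has a full subgraph consisting of two triangles with a common edge.
\end{lemma}

\begin{proof}
Suppose that among the vertices $1,2,3,4$ of $\Gamma(T)$ only $3$ and $4$ are non-adjacent. The argument $T$ is omitted from the notation. All five labels are $3$. For $i=1,2$ let $f_i$ be the third element of $F_{i3}$. By Lemma~\ref{l-classical}(ii), the lines $\cl\{f_1,e_2\}$ and $\cl\{f_2,e_1\}$ meet in a further element $g\in F_{123}$.

Consider the subsystem $L_1=\cl\{f_1,e_2,e_4\}$. By (O2) the walls of $T|L_1$ are $f_1,e_2,e_4$. They are pairwise adjacent; for $f_1=e_1(3T)$ and $e_4$ this follows from Lemma~\ref{l-refl}(ii). Let $u_1$ be the third element of $\cl\{f_1,e_4\}$, and let $w$ be the element next to $g$ on $\cl\{g,e_4\}$. Lemma~\ref{l-classical}(ii) gives $w\in\cl\{u_1,e_2\}$. Exchanging the roles of $1$ and $2$, one obtains $w\in\cl\{u_2,e_1\}$ with the same $w$, where $u_2$ is the third element of $\cl\{f_2,e_4\}$.

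Thus the rank three flat $L=\cl\{e_1,e_2,w\}$ contains $u_1$ and $u_2$. Let $y$ be the wall of $T|L$ other than $e_1,e_2$. The flat $L\cap F_{134}$ contains $e_1$ and $u_1$ but not $e_2$. By (O2) it contains $y$. Similarly $y\in F_{234}$. Hence $y\in F_{34}=\{e_3,e_4\}$, and $L$ equals $F_{123}$ or $F_{124}$. But neither of these contains $u_1$.
\end{proof}

\begin{prop}\label{p-bridge}
No diagram has a chordless cycle of length at least four. Consequently, an edge with label $4$ lies on no cycle.
\end{prop}

\begin{proof}
Choose such a cycle of minimal length $\ell$ among all topes, say with vertex set $J$ in $\Gamma(T)$. Let $k\in J$. By Lemma~\ref{l-refl}(ii), crossing $k$ can change the unlabeled graph on $J$ only by joining the two neighbors of $k$. This would contradict Lemma~\ref{l-diamond} if $\ell=4$, and the minimality if $\ell>4$. So all topes of $F_J(T)$ have a cycle as diagram.

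Contract a flat of rank $\ell-3$ in $F_J(T)$. By Lemma~\ref{l-refl}(iv) all diagrams of the result are triangles. Then it has no line with two elements, contrary to (O3). The last assertion follows because triangles have no label $4$.
\end{proof}

\section{Edges with label four}

An edge with label $4$ has to be turned into a pair of Cartan integers, and this can be done in two ways. A flat of type $\cD_3^2$ prescribes the choice. The purpose of this section is to show that these prescriptions never conflict.

Fix $i\ne j$. A \textit{domain} is a connected component $\Omega$ of the part of the tope graph where $m_{ij}=4$. For $T\in\Omega$, removing the edge $\{i,j\}$ splits $\Gamma(T)$ into two components $I_i\ni i$ and $I_j\ni j$. They do not depend on $T\in\Omega$. Indeed, by Lemma~\ref{l-refl}(ii) a new edge between them could only arise from crossing $i$ or $j$, and it would form a triangle with $\{i,j\}$.

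Call $k$ an \textit{exit} at $T\in\Omega$ if $kT\notin\Omega$. By Lemma~\ref{l-classical}(i) this happens if and only if $k\notin\{i,j\}$ and $F_{ijk}(T)\cong\cD_3^2$. In that case $m_{ij}(kT)=3$.

\begin{lemma}\label{l-square}
Let $T\in\Omega$, $k\in I_i\setminus\{i\}$ and $l\in I_j\setminus\{j\}$. Then $k$ and $l$ are not both exits at $T$. If $k$ is not an exit at $T$, then $l$ is an exit at $kT$ if and only if it is an exit at $T$.
\end{lemma}

\begin{proof}
If $k$ is not adjacent to $i$, or $l$ is not adjacent to $j$, this follows from Lemma~\ref{l-refl}(ii). Otherwise $k,i,j,l$ is a chordless path in the diagrams of the four topes $T,kT,lT,klT$. These topes induce the same tope of the rank two contraction $N=F_{ijkl}(T)/F_{kl}(T)$. It orders $N$ from the class of $e_i$ to the class of $e_j$.

For each of the four topes $T'$, the line $F_{ij}(T')$ embeds in $N$ with its order. Let $p(T')$ and $q(T')$ be the classes of the elements next to $e_i(T')$ and next to $e_j(T')$. Then $p(T')\le q(T')$, with equality if and only if $m_{ij}(T')=3$.

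The element next to $e_j(T')$ is $e_i(jT')$. Since $jkT'=kjT'$, crossing $k$ replaces it by an element of $\cl\{e_k,e_i(jT')\}$. This and the symmetric argument give
\[
q(kT')=q(T'),\qquad p(lT')=p(T').
\]
The contraction $F_{ijk}(T)/e_k$ has at most four elements, so $F_{ij}(T)$ maps onto it. Hence $p(kT)=q(T)$ if $k$ is an exit at $T$, and $p(kT)=p(T)$ otherwise. In the same way, $q(lT)=p(T)$ if $l$ is an exit.

If both are exits, then $p(klT)=q(T)>p(T)=q(klT)$, which is absurd. If $k$ is not an exit, then $p$ and $q$ take the same values at $klT$ as at $lT$.
\end{proof}

\begin{prop}\label{p-exit}
A domain cannot have both an exit in $I_i$ and an exit in $I_j$, even at different topes.
\end{prop}

\begin{proof}
Suppose that $\Omega$ has both. By symmetry assume that $2\le|I_i|\le|I_j|$.

\textit{Step 1. Persistence of exits.}
Let $l\in I_j$ be an exit at $T$. Then the $(I_i\cup\{j\})$-residue of $T$ lies in $\Omega$, and $l$ is an exit at each of its topes. Indeed, crossing $i$ or $j$ does not change $F_{ijl}$, and the other crossings are covered by Lemma~\ref{l-square}. The same holds with $i$ and $j$ exchanged.

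\textit{Step 2. The case $I_i=\{i,k\}$.}
Let $k$ be an exit at $T$. By Step~1 it is an exit throughout the $(I\setminus\{k\})$-residue of $T$. So this residue is all of $\Omega$. By Lemma~\ref{l-square} there is no exit in $I_j$, a contradiction.

\textit{Step 3. The case $n\ge7$.}
Let $l\in I_j$ be an exit at $T$, and let $k\in I_i$ be adjacent to $i$. Then $F_{ijl}(T)\cong\cD_3^2$ and $F_{ijk}(T)\cong\cD_3^3$. By Lemma~\ref{l-classical}(i), $e_i(T)$ lies on four lines in each of these flats. Thus $M/e_i(T)$ has a diagram with $m_{kj}=m_{jl}=4$. This contraction is connected of rank at least six, so Proposition~\ref{p-rank3} and Lemma~\ref{l-classical}(i) give a contradiction.

It remains to treat $n=6$ and $I_i=\{i,k,k'\}$. Call $T\in\Omega$ \textit{good} if its $\{k,k'\}$-residue lies in $\Omega$ and forms a star with three bends in $F_{I_i}(T)$. At a good tope there is no exit in $I_i$.

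\textit{Step 4. A good tope exists.}
Let $T$ have an exit in $I_j$, and set $U=F_{I_i\cup\{j\}}(T)$ and $e=e_j(T)$. Identify the topes of $U$ with the residue in Step~1. In their diagrams $j$ is adjacent only to $i$, with label $4$.

Whenever $e$ is a wall of a tope of $U$, it has index $j$. To see this, note that adjacent topes of $U/e$ correspond to the two opposite crossings of $e$ in a cycle as in (O4). These have the same index, because all $m_{jh}$ are even.

In $U/e$ the number $m_{kk'}$ is the same as in $U$. For $h\in\{k,k'\}$ the number $m_{ih}$ becomes $4$ if $h$ is adjacent to $i$ in $U$, and $2$ otherwise. Euler's formula for $U/e$ says that the sum of
\[
\frac1{m_{ik}}+\frac1{m_{ik'}}+\frac1{m_{kk'}}-1
\]
over all topes is $4$. A $\{k,k'\}$-residue with $2m$ topes and $\nu$ bends contributes
\[
2\Big(\frac\nu4+\frac{2m-\nu}2\Big)+2-2m=2-\frac\nu2 .
\]
Hence $\nu=3$ for some residue, and its topes are good.

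\textit{Step 5. All topes of $\Omega$ are good.}
Let $T$ be good. Two edges with label $4$ cannot meet at $i$. So Lemma~\ref{l-classical}(iii) gives $F_{I_i}(T)\cong A_3$, say with the path $i,k,k'$ as diagram. Identify the $I_i$-residue of $T$ with the flags of a tetrahedron, so that $i,k,k'$ change the vertex, the edge and the face.

The flags with a certain vertex $v$ lie in $\Omega$. At such a flag $k$ is not an exit, so $F_{ijk}\cong\cD_3^3$ and its whole $\{i,k\}$-residue lies in $\Omega$. Thus $\Omega$ contains all flags whose face contains $v$. Every other flag is reached from one of these by crossing $k'$, which is adjacent to neither $i$ nor $j$. Therefore the $I_i$-residue lies in $\Omega$ and consists of good topes.

Now let $l\in I_j$ with $lT\in\Omega$. By Lemma~\ref{l-refl}(ii), crossing $l$ maps the $\{k,k'\}$-residue of $T$ onto that of $lT$ and preserves bends. The image lies in $\Omega$. For $l=j$ this is clear, and otherwise it follows from Lemma~\ref{l-square}. So $lT$ is good.

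Since $\Omega$ is connected, all its topes are good. Hence there is no exit in $I_i$, a contradiction.
\end{proof}

\section{Connected simplicial oriented matroids of rank higher than five}

A simplicial arrangement is \textit{crystallographic} if its hyperplanes have defining linear forms such that the forms of the walls of each chamber generate the same lattice. These arrangements correspond to finite Weyl groupoids \cite{C1}. For a Weyl group $W$ write $W/K$ for the restriction of its arrangement to a flat of parabolic type $K$.

\begin{thm}\label{t-class}
Every connected simplicial oriented matroid of rank $n\ge6$ is realizable by a crystallographic arrangement. These oriented matroids are exactly $A_n$, the $\cD_n^s$ with $0\le s\le n$, and
\begin{center}
\begin{tabular}{ll}
$E_6$,\ $E_7/A_1$,\ $E_8/A_2$,\ $E_8/A_1^2$ & if $n=6$,\\
$E_7$,\ $E_8/A_1$ & if $n=7$,\\
$E_8$ & if $n=8$.
\end{tabular}
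\end{center}
\end{thm}

\begin{proof}
\textit{Step 1. Cartan integers.}
In every domain declare one of $i,j$ to be \textit{long}. If there is an exit in $I_i$, choose $j$. If there is an exit in $I_j$, choose $i$. Otherwise choose arbitrarily. This is possible by Proposition~\ref{p-exit}.

Set $c_{ij}(T)=0$ if $m_{ij}(T)=2$, and $c_{ij}(T)=1$ if $m_{ij}(T)=3$. If $m_{ij}(T)=4$ and $j$ is long, set $c_{ij}(T)=2$ and $c_{ji}(T)=1$. These numbers are constant on $\{i,j\}$-residues.

On each residue of rank three they are the Cartan integers of a set of roots realizing its flat. For a connected flat this follows from Lemma~\ref{l-classical}(iv). Note that for $\cD_3^2$ the third vertex is an exit wherever a label $4$ occurs, and that a residue of type $\cD_3^3$ lies in a single domain. A disconnected flat has type $A_1^3$, $A_1\times A_2$ or $A_1\times B_2$, and in the last case the residue again lies in a single domain.

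\textit{Step 2. Roots.}
Attach a basis $(\alpha_i(T_0))_{i\in I}$ of $\ZZ^n$ to one tope $T_0$, and propagate it by
\[
\alpha_i(iT)=-\alpha_i(T),\qquad \alpha_j(iT)=\alpha_j(T)+c_{ij}(T)\alpha_i(T)\quad(j\ne i).
\]
Going around an $\{i,j\}$-residue returns each $\alpha_k$ to itself, since by Step~1 the computation takes place in a realization of a flat of rank three. By (O4) every tope $T$ receives a well-defined basis of $\ZZ^n$.

For $e=e_i(T)$ set $\alpha_e=T(e)\alpha_i(T)$. This does not depend on $T$. Indeed, the tope graph of $M/e$ is connected, so any two topes with wall $e$ are linked by a chain of rank two residues whose lines contain $e$. In each of these the vectors are the roots of $A_1^2$, $A_2$ or $B_2$.

\textit{Step 3. Positivity.}
It is claimed that for all $T$ and $e$, the vector $T(e)\alpha_e$ is a nonnegative combination of the $\alpha_i(T)$. The argument is the usual one for Coxeter groups and groupoids, compare \cite{HY}. Use induction on the distance from $T$ to a nearest tope $T'$ with wall $e$. If $T'=T$ there is nothing to prove.

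Otherwise $T'(e)=T(e)$, and some wall $f\ne e$ of $T'$ separates $T'$ from $T$. Let $X$ be the face of $T'$ with zero set $\cl\{e,f\}$. The tope $T''=X\circ T$ is closer to $T$ than $T'$, and it agrees with $T$ on this line. Let $g,g'$ be its walls on the line. In the root system of rank two, $T(e)\alpha_e$ is a nonnegative combination of $T(g)\alpha_g$ and $T(g')\alpha_{g'}$. The induction hypothesis applies to both.

\textit{Step 4. The realization.}
Regard the $\alpha_e$ as linear forms. By Step~3, the cone on which all $\alpha_i(T)$ are positive is a chamber of their arrangement, and its sign vector is $T$. The neighboring chambers belong to the topes $iT$. Hence all chambers arise in this way. An oriented matroid is determined by its topes, so the arrangement realizes $M$. It is crystallographic by construction.

By the classification in \cite{CH}, the irreducible crystallographic arrangements of rank at least four are exactly the restrictions of irreducible Weyl arrangements; see \cite[Thm.~3.7]{CL}. Those of rank at least six are the ones listed.
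\end{proof}

\section{Eulerian polynomials}

The nonzero covectors of $M$ form a triangulation of the sphere of dimension $n-1$. Let $f_j$ be the number of its faces with $j$ vertices. The \textit{Eulerian polynomial} of $M$ is the $h$-polynomial
\[
h_M(t)=\sum_{j=0}^nf_jt^j(1-t)^{n-j}.
\]
It counts topes by the number of walls separating them from a fixed tope.

\begin{thm}\label{t-real}
The Eulerian polynomial of every simplicial oriented matroid has only real zeros. In particular this holds for every simplicial hyperplane arrangement.
\end{thm}

\begin{proof}
Since $h_M$ is multiplicative on direct sums, one may assume that $M$ is connected.

\textit{Step 1. The case $n\le5$.}
Pairwise adjacent vertices are pairwise conformal cocircuits, and their composition is a face containing all of them. So the triangulation is flag. By \cite{Ga}, the $h$-polynomial of a flag sphere of dimension at most four has only real zeros.

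For $n\ge6$ one can use Theorem~\ref{t-class}. The assertion is classical for $A_n$, and for $E_6,E_7,E_8$ it is contained in \cite{Br}.

\textit{Step 2. The series $\cD_n^s$.}
This step follows the method of Yang and Zhang \cite{YZ}. Let $a_n,b_n,d_n$ be the Eulerian polynomials of $A_n,B_n,D_n$. The following identities are known, see \cite{St} and \cite{YZ}:
\begin{align*}
b_n(t)-d_n(t)&=n2^{n-1}t\,a_{n-2}(t),\\
(1+t)^{n+1}a_{n-1}(t)&=b_n(t^2)+2^nt\,a_{n-1}(t^2),\\
a_{n-1}(t)&=(1+(n-1)t)a_{n-2}(t)+t(1-t)a_{n-2}'(t).
\end{align*}
The hyperplane $x_p=0$ can cut a face of $D_n$ only if $|x_p|<|x_q|$ on this face for all $q\ne p$. So each face is cut by at most one coordinate hyperplane. By symmetry the face numbers of $\cD_n^s$ are affine functions of $s$. Hence
\[
h_{\cD_n^s}(t)=b_n(t)+(s-n)2^{n-1}t\,a_{n-2}(t).
\]
Set $P(t)=(1+t)a_{n-1}(t)+(s-n)t\,a_{n-2}(t)$. By the second identity, the even part of $(1+t)^nP(t)$ is $h_{\cD_n^s}(t^2)$. Write $a_{n-2}(t)=\prod_\mu(t+r_\mu)$ with $r_\mu>0$. The third identity gives
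\[
\frac{P(t)}{t\,a_{n-2}(t)}=t+\frac1t+s+\sum_\mu\frac{r_\mu t+1}{t+r_\mu}.
\]
The right hand side has positive real part if $\operatorname{Re}t>0$. Thus $(1+t)^nP(t)$ has no zeros in the open right half-plane. By the Hermite--Biehler theorem, $h_{\cD_n^s}$ has only real zeros.

\textit{Step 3. The four exceptional restrictions.}
Here $n\in\{6,7\}$, and
\[
h_M(t)=(1+t)^n\gamma\big(t/(1+t)^2\big),\qquad \gamma(x)=1+\gamma_1x+\gamma_2x^2+\gamma_3x^3 .
\]
The coefficients are computed in Appendix~\ref{a-comp}. In all four cases
\[
\gamma(0)>0,\qquad\gamma(-1/100)<0,\qquad\gamma(-1/2)>0,\qquad\gamma_3>0.
\]
So $\gamma$ has three negative zeros. Each of them gives two real zeros of $h_M$. For $n=7$ the remaining zero is $-1$.
\end{proof}

\appendix
\section{Computations for the exceptional restrictions}
\label{a-comp}

Let $W$ have rank $r$, and let $\nu_K(W)$ be the number of its parabolic subsystems of type $K$. In the four cases needed, these subsystems are all conjugate. Count the pairs consisting of a face of the Coxeter complex and a flat of type $K$ containing it. This gives
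\[
f_j(W/K)=\frac1{\nu_K(W)}\sum_{|J|=r-j}[W:W_J]\,\nu_K(W_J),
\]
where $J$ runs over sets of simple roots.

The number $\nu_{A_1}$ is the number $N$ of positive roots. An irreducible simply laced system with Coxeter number $h$ has $\nu_{A_2}=N(h-2)/3$, and $\nu_{A_2}$ is additive on components. Finally, $\nu_{A_1^2}=\binom N2-3\nu_{A_2}$. The types of the sets $J$, with their multiplicities, are as follows.

\begin{center}
\begin{tabular}{c|c|l}
$W$ & $|J|$ & types\\ \hline
$E_7$ & 6 & $A_6$, $A_1A_5$, $A_2A_4$, $A_1A_2A_3$, $A_1D_5$, $D_6$, $E_6$\\
$E_7$ & 5 & $3A_5$, $5A_1A_4$, $3A_2A_3$, $3A_1^2A_3$, $3A_1A_2^2$, $A_1^3A_2$, $A_1D_4$, $2D_5$\\ \hline
$E_8$ & 7 & $A_7$, $A_1A_6$, $A_3A_4$, $A_1A_2A_4$, $A_2D_5$, $D_7$, $A_1E_6$, $E_7$\\
$E_8$ & 6 & $3A_6$, $3A_1A_5$, $4A_2A_4$, $4A_1^2A_4$, $2A_3^2$, $4A_1A_2A_3$,\\
 & & $2A_1^2A_2^2$, $A_2D_4$, $3A_1D_5$, $D_6$, $E_6$
\end{tabular}
\end{center}

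For the top face number $f_n$ only sets $J$ of type $K$ contribute. There are $7,7,21,8$ of them, in the order of the rows below. The coefficients of $\gamma$ are determined by
\[
\gamma_1=f_1-2n,\qquad \gamma_2=f_2-(2n-3)f_1+2n(n-2),\qquad f_n=\sum_{i=0}^32^{n-2i}\gamma_i,
\]
where $\gamma_0=1$.

\begin{center}
\small
\begin{tabular}{l|c|rrr|rrr}
 & $n$ & $f_1$ & $f_2$ & $f_n$ & $\gamma_1$ & $\gamma_2$ & $\gamma_3$\\ \hline
$E_7/A_1$ & 6 & 3480 & 55320 & 161280 & 3468 & 24048 & 9536\\
$E_8/A_2$ & 6 & 14076 & 238716 & 725760 & 14064 & 112080 & 52352\\
$E_8/A_1^2$ & 6 & 18616 & 320056 & 967680 & 18604 & 152560 & 59712\\
$E_8/A_1$ & 7 & 119954 & 3141936 & 23224320 & 119940 & 1822512 & 2403008
\end{tabular}
\end{center}

\end{document}
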